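# A Near-Optimal Approximation for the $k$-Arc-Connected Spanning Multisubgraph Problem

Claude

*Autonomous unpublished manuscript*

## Abstract

In the $k$-Arc-Connected Spanning Multisubgraph Problem ($k$-ACSM), we are given a digraph with nonnegative arc costs and seek a cheapest multiset of arcs that crosses every cut at least $k$ times in each direction. Combining two rooted solutions gives a $2$-approximation. We give a randomized $\big(1+O(\frac{\log\log k}{\log k})\big)$-approximation relative to the natural cut LP. The guarantee holds for arbitrary costs and does not depend on the number $n$ of vertices.

Our main tool is a directed counterpart of Karger's sampling theorem. Sampling arcs independently can disconnect a digraph of arbitrarily high connectivity. We show that the arcs can always be grouped into trails so that sampling the trails preserves connectivity almost proportionally. As consequences, a $\lambda$-arc-connected digraph with $\lambda/\log n\to\infty$ splits into two spanning subgraphs of arc-connectivity $(\frac12-o(1))\lambda$, and a weighted digraph whose minimum dicut weight $\tau$ satisfies $\tau/\log n\to\infty$ packs $(\frac12-o(1))\tau$ dijoins.

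## 1 Introduction

Many directed network design problems have the same simple $2$-approximation. One fixes a root, optimally covers the cuts directed away from it, optimally covers the cuts directed towards it, and returns the union. For strong connectivity, this algorithm is due to Frederickson and JáJá [FJ81]. Its weakness is that the two solutions need not share any arcs.

Neuwohner, Silina and Zlatin [NSZ25] overcame this weakness for directed tree augmentation. They obtain the ratio $1.75+\varepsilon$ when the cuts form a cross-free family and the costs have bounded ratio. They also consider covering cuts twice with links that may be bought repeatedly. We study repeated covering for the family of *all* cuts of a digraph, with no restriction on the costs.

**The $k$-Arc-Connected Spanning Multisubgraph Problem.** The input of $k$-ACSM is a strongly connected digraph $G=(V,E)$ on $n$ vertices, costs $c\colon E\to\mathbb R_{\ge0}$, and a positive integer $k$. The task is to find a cheapest integral solution of

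$$
\mathrm{LP}_k:=\min\{\,c(x): x(\delta^-(U))\ge k\text{ for all }\emptyset\ne U\subsetneq V,\ x\ge0\,\}. \tag{1}
$$

Arcs of cost zero can model an existing network. The problem therefore includes covering every dicut of a given digraph $k$ times with directed links, which for $k=1$ is Strong Connectivity Augmentation.

The algorithm above costs at most $2\,\mathrm{LP}_k$. For $k=1$, the integrality gap of (1) is at least $3/2$ [LOS12], so repeating a single strongly connected subgraph cannot in general come close to $\mathrm{LP}_k$. Our main result is that the integrality gap and the approximation ratio nevertheless both tend to $1$.

**Theorem 1.1.** *There is a randomized polynomial-time algorithm that, given an instance of $k$-ACSM with $k\ge3$, returns a feasible solution of expected cost at most*

$$
\Big(1+O\Big(\frac{\log\log k}{\log k}\Big)\Big)\cdot \mathrm{LP}_k .
$$

In particular, the ratio is below $2$ once $k$ exceeds an absolute constant. We know of no earlier guarantee for general costs that tends to $1$ independently of $n$.

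The proof rests on a decomposition of highly connected digraphs into trails. The same decomposition gives a sampling theorem.

**Theorem 1.2.** *For every $\varepsilon\in(0,1)$ there is a constant $C$ with the following property. The arcs of every $N$-arc-connected digraph on $n\ge2$ vertices can be partitioned into directed trails such that, for every $p\le1$ with $pN\ge C\ln n$, keeping each trail independently with probability $p$ gives a $(1-\varepsilon)pN$-arc-connected spanning subgraph with probability at least $1-n^{-3}$.*

This has consequences for several packing problems. A *dicut* is a cut all of whose arcs cross in the same direction, and a *dijoin* is an arc set that meets every dicut.

**Theorem 1.3.** *For every $\varepsilon\in(0,1)$ there is a constant $C$ such that the following hold for every digraph $D$ on $n\ge2$ vertices and all positive integers $a,b,q$.*

1. *If $D$ has arc-connectivity at least $(1+\varepsilon)(a+b)+C\ln n$, then its arcs can be partitioned into an $a$-arc-connected and a $b$-arc-connected spanning subgraph. In particular, $D$ contains $a$ out-arborescences and $b$ in-arborescences, all spanning and pairwise arc-disjoint, with arbitrarily prescribed roots.*
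2. *If $D$ has arc-connectivity at least $(2+2\varepsilon)q+C\ln n$, then it contains $q$ arc-disjoint strongly connected spanning subgraphs.*
3. *Suppose that $D$ is weakly connected and has nonnegative integer arc weights $w$ under which every dicut weighs at least $(2+2\varepsilon)q+C\ln n$. Then there are $q$ dijoins such that each arc $e$ lies in at most $w(e)$ of them.*

The coefficient of $a+b$ in part 1 is asymptotically optimal, even for the statement about arborescences. Indeed, the arborescences need $(a+b)(n-1)$ arcs, while an $N$-regular $N$-arc-connected digraph has only $Nn$.

Our results have three limitations. Theorem 1.1 gives no improvement for small $k$. It uses the freedom to buy an arc repeatedly, so it does not cover the version with unit capacities. Finally, Theorems 1.2 and 1.3, unlike Theorem 1.1, require connectivity $\Omega(\log n)$.

**Further related work.** For the undirected analogue of $k$-ACSM, Karger's sampling theorem gives the ratio $1+O(\sqrt{\log n/k})$ [Kar99]. Pritchard [Pri11] conjectured that $1+O(1/k)$ is achievable. Karlin, Klein, Oveis Gharan and Zhang [KKOZ22] removed the dependence on $n$, obtaining $1+O(1/\sqrt k)$, and Hershkowitz, Klein and Zenklusen [HKZ24] proved the conjecture. Theorem 1.1 is a directed counterpart of these results, with a slower rate. In digraphs with unit costs, ratios $1+O(1/k)$ are known [GGTW09, LOS12].

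Thomassen [Tho89] conjectured that some constant arc-connectivity forces an in-arborescence and an out-arborescence that are arc-disjoint. Bang-Jensen and Yeo [BY04] conjectured the same for two strongly connected spanning subgraphs. Theorem 1.3 concerns the complementary question of how much can be packed when the connectivity is large.

Woodall conjectured that a digraph with minimum dicut size $\tau$ has $\tau$ disjoint dijoins. Schrijver [Sch80] disproved the weighted version, which is due to Edmonds and Giles. Shepherd and Vetta [SV05] found a half-integral packing of value $\tau/2$ and asked for an integral packing of value $\Omega(\tau)$. Cornuéjols, Liu and Ravi [CLR23] obtained $\lfloor\tau/6\rfloor$ dijoins in unweighted digraphs. When $\tau/\log n\to\infty$, Theorem 1.3 gives $(\frac12-o(1))\tau$ dijoins, with or without weights.

**Organization of the paper.** Section 2 fixes notation and states the classical results that we use. Section 3 explains why the undirected sampling argument fails in digraphs. Section 4 states our decomposition theorem and outlines the proofs. We prove the decomposition theorem in Section 5, Theorems 1.2 and 1.3 in Section 6, and Theorem 1.1 in Section 7.

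## 2 Preliminaries

Digraphs may have parallel arcs. For an arc set $F$ and a vertex set $U$, let $d^-_F(U)$ and $d^+_F(U)$ count the arcs of $F$ that enter and leave $U$. A digraph $(V,A)$ is *$N$-arc-connected* if $d^-_A(U)\ge N$ for all $\emptyset\ne U\subsetneq V$. Equivalently, for any fixed vertex $r$, both $d_A^-(U)$ and $d_A^+(U)$ are at least $N$ for all nonempty $U\subseteq V\setminus\{r\}$. Input digraphs have no loops.

A *trail* is a directed walk $v_0,v_1,\dots,v_\ell$ that repeats no arc. Its *ends* are $v_0$ and $v_\ell$. A *visit* of $v$ is a position $i$ with $0<i<\ell$ and $v_i=v$. A vertex that has a visit is an *inner vertex*. We identify a trail with its arc set when counting arcs in cuts.

To *split off* two arcs $(u,s)$ and $(s,v)$ means to replace them by one arc $(u,v)$, which may be a loop.

**Theorem 2.1 (Mader [Mad74, Mad82]).** *Let $D$ be an $N$-arc-connected digraph with at least two vertices, where $N$ is a positive integer. Suppose that deleting any arc destroys $N$-arc-connectivity. Then some vertex $s$ has in-degree and out-degree exactly $N$. The arcs entering $s$ can be paired with those leaving $s$ so that splitting off all pairs and deleting $s$ leaves an $N$-arc-connected digraph.*

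The pairs can be found one at a time with maximum flow computations.

**Theorem 2.2 (Frank [Fra79]).** *Let $(V,E)$ be strongly connected with nonnegative costs $c$. Let $H$ be a multiset of arcs on $V$, let $r\in V$, and let $k$ be an integer. Then*

$$
\min\{\,c(y): y\in\mathbb R^E_{\ge0},\ \ y(\delta^-(U))\ge k-d_H^-(U)\text{ for all }\emptyset\ne U\subseteq V\setminus\{r\}\,\}
$$

*has an integral optimum solution. The same holds with leaving arcs in place of entering arcs.*

These polyhedra are integral and their constraints can be separated by minimum cut computations. An integral optimum can therefore be found in polynomial time.

**Theorem 2.3 (Edmonds [Edm73]).** *An $a$-arc-connected digraph contains $a$ arc-disjoint spanning out-arborescences with any prescribed, not necessarily distinct, roots. The same holds for in-arborescences.*

We also use the Chernoff bound. If $S$ is a sum of independent variables with values in $[0,M]$ and $\mathbb E[S]\ge\mu$, then

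$$
\Pr[S<(1-\varepsilon)\mu]\le \exp\big(-\varepsilon^2\mu/(2M)\big). \tag{2}
$$

## 3 Comparison with previous work

### 3.1 Sampling in undirected graphs …

An undirected graph has only $n^{O(\alpha)}$ cuts within a factor $\alpha$ of the minimum. Hence a union bound shows that independent sampling preserves all cuts, provided that their expected size is $\Omega(\log n)$ [Kar99]. To remove the dependence on $n$, the algorithm of [KKOZ22] samples spanning trees and then repairs the cuts that are too small. We follow this plan of sampling and repairing.

### 3.2 … and what goes wrong in digraphs

Take $N$ internally disjoint paths of length $\ell$ from a vertex $s$ to a vertex $t$. Add $N$ parallel arcs from $t$ to every other vertex, and $N$ parallel arcs from every inner path vertex to $s$. This digraph is $N$-arc-connected and has at least $\ell^N$ minimum cuts.

Now keep each arc with probability $1/2$. The vertex $s$ reaches $t$ only if an entire path survives, which has probability at most $N2^{-\ell}$. So no level of connectivity makes independent sampling safe. In this example each path has to be sampled as a single unit.

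Large units create a second difficulty. If one unit contains most of the arcs at a vertex, then that vertex's degree in the sample is not concentrated. We need units that are long where necessary and yet spread out at every vertex. For Eulerian digraphs, short cycles have been used as such units [CGP+18]. General digraphs need not decompose into cycles at all.

## 4 Our contribution

### 4.1 Ears, gaps and marked visits

Suppose that the vertices are numbered $1,\dots,n$. We identify each vertex with its number. An *ear* is a trail whose two ends, which may coincide, are larger than all of its inner vertices.

If an ear visits $v$, then the visits of $v$ divide it into subtrails, which we call *$v$-gaps*. The first and the last of these are *outer* gaps, and the others are *inner* gaps. Every visit has an *in-gap*, which ends at it, and an *out-gap*, which starts at it. The *level* of a gap is its largest vertex.

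To see the purpose of these notions, let $v$ be the largest vertex of a set $U$. An in-gap of $v$ of level greater than $v$ passes through a vertex outside $U$ and then enters $U$. Thus the visits of $v$ certify all cuts whose largest vertex is $v$ at once. This replaces exponentially many conditions by $n-1$.

For the rest of the paper, given $\varepsilon\in(0,\frac1{10}]$, we set

$$
\eta:=\varepsilon/18,\qquad m:=\lceil\eta^{-2/\eta}\rceil,\qquad M:=2m .
$$

**Theorem 4.1 (decomposition theorem).** *Let $N$ be a positive integer and let $D=(V,A)$ be $N$-arc-connected. A randomized polynomial-time algorithm computes a numbering of $V$, a partition of $A$ into ears, a set $T_v$ of "marked" visits of each vertex $v<n$, and a set $Z(a)\subseteq V$ for each arc $a$, with the following properties.*

1. *Every ear contains at most $M$ marked visits of each vertex.*
2. *If $g$ is the in-gap or the out-gap of a marked visit of $v$, then the level of $g$ is greater than $v$ and belongs to $Z(a)$ for every arc $a$ of $g$.*
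3. *$\mathbb E|Z(a)|\le2/\eta$ for every arc $a$.*
4. *With probability at least $1-2n\exp(-\eta^2N/(2M))$, we have $|T_v|\ge(1-\varepsilon)N$ for all $v<n$.*

We call the decomposition *successful* if the event in property 4 occurs. It is essential that $M$ depends on neither $N$ nor $n$. This lets us pass from a very fine fractional solution to constant connectivity in a single round of sampling.

### 4.2 Cutting off loops at random

Applying Theorem 2.1 repeatedly produces ears in which every vertex $v<n$ has $N$ visits, with all gaps of level greater than $v$. However, all of these visits could lie on one ear.

We therefore change the splitting step. When two trails that share a vertex are about to be joined, we occasionally cut off a closed trail instead. We cut at the *first* shared vertex of the first trail, or at the *last* shared vertex of the second. One such cut stops the number of visits from growing for all shared vertices simultaneously. A potential argument shows that rare cuts keep almost all visits in groups of constant size.

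### 4.3 Repairing the sample

Properties 1, 2 and 4 quickly give Theorem 1.2. For constant $k$, however, the sample will contain some deficient cuts. An expensive arc can lie in very many cuts, so it does not suffice that each cut is unlikely to be deficient.

The sets $Z(a)$ address this. We associate one unlikely event with every pair $(a,z)$, where $z\in Z(a)$. We then show that every deficient cut contains at least $\varepsilon N$ arcs for which one of these events has occurred. By property 3, those arcs give a cheap fractional repair, and Theorem 2.2 makes the repair integral.

## 5 Constructing the decomposition

In this section we prove Theorem 4.1.

### 5.1 The splitting algorithm

We maintain an $N$-arc-connected digraph $D'$, initially equal to $D$. Each arc $(u,v)$ of $D'$ is represented by a $u$-$v$-trail in $D$, which we call *open*. Initially every open trail is a single arc. We also maintain a collection of *finished* trails. The open and finished trails always partition $A$.

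For $s=1,\dots,n-1$, perform the following round.

1. Delete arcs of $D'$, including all loops, until it is minimally $N$-arc-connected. Declare the trails of the deleted arcs finished.
2. Choose a vertex and a pairing as in Theorem 2.1. Give this vertex the number $s$.
3. Split off the $N$ pairs one at a time. Obtain the trail of each new arc by the *merge* described below. Then delete $s$ from $D'$.

After the last round, give the remaining vertex the number $n$ and declare all open trails finished.

**Merging two trails.** Let $P$ and $Q$ be the trails of a pair, where $P$ ends at $s$ and $Q$ starts at $s$. A vertex is *common* if it is an inner vertex of both. If there is no common vertex, we perform a join. Otherwise, we use fresh randomness to choose one of three operations.

- **Join** (probability $1-2\eta$). The new open trail is $P$ followed by $Q$. Its visit of $s$ is marked.
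- **Left cut** (probability $\eta$). Take the first visit on $P$ of any common vertex, and call this vertex $w$. Take any visit of $w$ on $Q$.
- **Right cut** (probability $\eta$). Take the last visit on $Q$ of any common vertex, and call this vertex $w$. Take any visit of $w$ on $P$.

For either kind of cut, divide $P=P_1P_2$ and $Q=Q_1Q_2$ at the two chosen visits. The new open trail is $P_1Q_2$. The closed trail $Q_1P_2$, which runs from $s$ to $w$ and back to $s$, is declared finished.

Visits keep their marks, subject to two exceptions.

- **(U1)** In a cut, the two chosen visits of $w$ lose their marks, and the visits of $w$ at the two new junctions are unmarked. If a common vertex $v\ne w$ has visits on both $Q_1$ and $P_2$, then we unmark its last visit on $Q_1$ and its first visit on $P_2$.
- **(U2)** If the new open trail has more than $m$ marked visits of some vertex, then we unmark all of them.

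Finally, we define the sets $Z(a)$. Consider a merge that has a common vertex. An arc is *exposed* in this merge if it lies on $P$ after the first visit of a common vertex, or on $Q$ before the last visit of a common vertex. Let $Z(a)$ consist of the ends of the finished trail containing $a$, together with every $s$ such that $a$ is exposed in a merge of round $s$.

The algorithm runs in time polynomial in the size of $D$.

### 5.2 Structure of the ears

At the start of round $s$, the inner vertices of every open trail are smaller than $s$, and its ends have not yet been numbered. Step 1 removes all loops, so no trail produced by a merge in this round is merged again in the same round. It follows that every open or finished trail is an ear. This includes the trail $Q_1P_2$ finished by a cut, both of whose ends are $s$.

By (U2), an open trail has at most $m$ marked visits of any vertex. A trail finished by a cut has at most $2m=M$. This proves property 1.

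An inner $v$-gap is *created* by a join if it runs from the last visit of $v$ on $P$ to the first visit of $v$ on $Q$. If the join takes place in round $s$, then this gap has level $s>v$, and all of its arcs are exposed in that merge.

**Lemma 5.1.** *Every inner gap of an open trail was created by a join. On a finished trail, every inner gap that is the in-gap or the out-gap of a marked visit was created by a join.*

*Proof.* We prove the first statement by induction on the number of merges. After a join, every inner gap is an inner gap of $P$, is an inner gap of $Q$, or has just been created.

Consider a left cut. No inner vertex of $P_1$ is common, so no vertex has a visit on $P_1Q_2$ strictly before the junction and another visit at or after it. Hence every inner gap of $P_1Q_2$ is an inner gap of $P$ or of $Q$. Right cuts are symmetric.

For the second statement, it remains to consider a trail $Q_1P_2$ finished by a cut. An inner gap contained in $Q_1$ or in $P_2$ is an inner gap of $Q$ or of $P$. This covers all inner $w$-gaps. Any other inner gap passes over the junction, so it runs from the last visit on $Q_1$ to the first visit on $P_2$ of a common vertex $v\ne w$. Rule (U1) unmarks both of these visits. ∎

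Property 2 follows. For inner gaps it is given by Lemma 5.1 and the observation preceding it. The level of an outer gap is an end of its ear. This end is larger than $v$ and belongs to $Z(a)$ for every arc $a$ of the ear.

**Lemma 5.2.** *$\mathbb E|Z(a)|\le2/\eta$ for every arc $a$.*

*Proof.* Whether $a$ is exposed in a merge is determined before the operation is chosen. If $a$ is exposed on $P$, then a left cut places it in $P_2$. If it is exposed on $Q$, then a right cut places it in $Q_1$. So at every exposure, with conditional probability at least $\eta$, the arc moves to a finished trail and is never exposed again. The expected number of exposures is thus at most $1/\eta$, and $\mathbb E|Z(a)|\le2+1/\eta\le2/\eta$. ∎

### 5.3 Bounding the number of lost marks

Fix a vertex $v<n$. Round $v$ consists of $N$ merges, each of which can create one mark for $v$. A mark is lost if that merge is a cut, or if the mark is later removed by (U1) or (U2).

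**Lemma 5.3.** *With probability at least $1-\exp(-4\eta N/3)$, the cuts in round $v$ and rule (U1) together cause at most $16\eta N$ losses for $v$.*

*Proof.* After round $v$, at most $N$ open trails visit $v$. This number never increases afterwards, and it decreases in every merge in which $v$ is common. So $v$ is common in at most $N$ merges.

Together with round $v$, this gives at most $2N$ relevant merges. Whether a merge is relevant is known before its operation is chosen, and it is a cut with conditional probability at most $2\eta$. The number of relevant cuts is therefore stochastically dominated by a binomial variable with parameters $2N$ and $2\eta$. This variable exceeds $8\eta N$, twice its mean, with probability at most $\exp(-4\eta N/3)$. Each relevant cut causes at most two such losses. ∎

**Lemma 5.4.** *With probability at least $1-\exp(-\eta^2N/(2M))$, rule (U2) removes at most $2\eta N$ marks of $v$.*

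*Proof.* Let $\theta:=\eta/2$ and $\varphi(t):=t^{1+\theta}/m^\theta$. Write $\mu(P)$ for the number of marked visits of $v$ on a trail $P$. From the end of round $v$ onwards, consider the potential

$$
\Phi:=\sum_{P\text{ open}}\varphi(\mu(P))\;+\;\big(\text{number of marks of $v$ removed by (U2) so far}\big).
$$

Initially there are at most $N$ marks, all on different trails. So the initial value satisfies $\Phi_0\le Nm^{-\theta}\le\eta N$.

Finishing a trail does not increase $\Phi$, and neither does (U1). Rule (U2) does not increase it either, because $\varphi(t)\ge t$ for $t>m$.

Now consider a merge with $\mu(P)=\alpha$ and $\mu(Q)=\beta$. If $\alpha\beta=0$, then $\Phi$ does not increase. Otherwise $v$ is common, and the new open trail has

- at most $\alpha+\beta$ marks of $v$ after a join;
- at most $\beta$ after a left cut, since $v$ is not an inner vertex of $P_1$;
- at most $\alpha$ after a right cut, since $v$ is not an inner vertex of $Q_2$.

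Put $y:=\varphi(\alpha)+\varphi(\beta)$. As $\alpha,\beta\le m$, we have $y\le M$. Convexity gives $\varphi(\alpha+\beta)\le2^\theta y\le(1+\theta)y$. Hence the change in $\Phi$ is at most

$$
\Delta:=\begin{cases}\theta y&\text{for a join},\\ -\varphi(\alpha)&\text{for a left cut},\\ -\varphi(\beta)&\text{for a right cut}.\end{cases}
$$

Conditional on the past, $|\Delta|\le y$ and $\mathbb E[\Delta]\le\theta y-\eta y=-\eta y/2$. Set $\gamma:=\eta/(2M)$. Using $e^t\le1+t+t^2$ for $|t|\le1$, we obtain

$$
\mathbb E\big[e^{\gamma\Delta}\big]\le1-\frac{\gamma\eta y}{2}+\gamma^2y^2\le1 .
$$

Thus $e^{\gamma\Phi}$ is a supermartingale. By Markov's inequality, the final value of $\Phi$ exceeds $2\eta N$ with probability at most $e^{-\gamma\eta N}=\exp(-\eta^2N/(2M))$. This final value is the number of marks removed by (U2). ∎

By Lemmas 5.3 and 5.4, we have $|T_v|\ge(1-18\eta)N=(1-\varepsilon)N$, except with probability at most $2\exp(-\eta^2N/(2M))$. A union bound over $v$ gives property 4 and completes the proof of Theorem 4.1.

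## 6 Sampling and packing

Write $\mu_v(P)$ for the number of marked visits of $v$ on an ear $P$.

**Proposition 6.1.** *Let $U$ be a nonempty vertex set with largest element $v<n$. Every ear $P$ of the decomposition satisfies $d_P^-(U)\ge\mu_v(P)$ and $d_P^+(U)\ge\mu_v(P)$.*

*Proof.* By property 2, the in-gap of a marked visit of $v$ contains a vertex outside $U$. It ends in $U$, so it contains an arc entering $U$. Distinct visits of $v$ have arc-disjoint in-gaps. The argument for out-gaps is symmetric. ∎

*Proof of Theorem 1.2.* After rescaling $\varepsilon$, it suffices to obtain connectivity $(1-\varepsilon)^2pN$ for $\varepsilon\le\frac1{10}$. Let $C:=8M/\eta^2$.

We may assume $N\ge C\ln n$, since otherwise no $p$ qualifies. The decomposition of Theorem 4.1 is then successful with probability at least $1-2n^{-3}>0$. Fix a successful decomposition, and let $H$ be the union of the sampled ears.

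For $v<n$, let $S_v$ be the sum of $\mu_v(P)$ over the sampled ears. This is a sum of independent variables in $[0,M]$, with mean at least $(1-\varepsilon)pN$. By (2),

$$
\Pr\big[S_v<(1-\varepsilon)^2pN\big]\le\exp\Big(-\frac{\varepsilon^2(1-\varepsilon)pN}{2M}\Big)\le n^{-4}.
$$

With probability at least $1-n^{-3}$, none of these events occurs. Proposition 6.1 then gives $d^-_H(U),d^+_H(U)\ge(1-\varepsilon)^2pN$ for every nonempty $U\subseteq V\setminus\{n\}$. ∎

*Proof of Theorem 1.3.* Choose $\varepsilon'$ with $1-\varepsilon'=1/(1+\varepsilon)$. Let $C'$ be the constant of Theorem 1.2 for $\varepsilon'$, and put $C:=4C'$.

*Part 1.* Let $N$ be the arc-connectivity of $D$. Put $a':=a+C'\ln n$ and $b':=b+C'\ln n$, so that $(1-\varepsilon')N\ge a'+b'$. Take the trails of Theorem 1.2. Independently colour each trail red with probability $a'/(a'+b')$, and blue otherwise.

Theorem 1.2 applies to each colour. With probability at least $1-2n^{-3}>0$, the red subgraph is $a$-arc-connected and the blue subgraph is $b$-arc-connected. Theorem 2.3 then supplies the arborescences.

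*Part 2.* Apply part 1 with $a=b=q$ and a common root. Pair each out-arborescence with an in-arborescence.

*Part 3.* Let $\tau$ be the minimum dicut weight. (If there is no dicut, the claim is trivial.) As in [SV05, CLR23], form a digraph $\widehat D$ with $\tau$ copies of every arc $e$ and $w(e)$ copies of its reverse.

Let $\emptyset\ne U\subsetneq V$. If an arc of $D$ enters $U$, then its $\tau$ copies do. Otherwise, the arcs of $D$ leaving $U$ form a dicut, and at least $\tau$ reversed copies enter $U$. Thus $\widehat D$ is $\tau$-arc-connected, and part 2 gives $q$ arc-disjoint strongly connected spanning subgraphs of it.

For each subgraph, collect the arcs of $D$ of which it uses a reversed copy. This set meets every dicut. Each arc $e$ is collected at most $w(e)$ times. ∎

## 7 The approximation algorithm

Fix $\varepsilon\in(0,\frac1{10}]$ and assume that

$$
k\ge k_0(\varepsilon):=10M\eta^{-2}\ln(1/\eta). \tag{3}
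$$

We will compute a solution of expected cost at most $(1+10\varepsilon)\mathrm{LP}_k$.

### 7.1 Sampling and repairing

Let $x$ be an optimum solution of (1) with requirement $1$. We may assume $x\le1$. Note that $\mathrm{LP}_k=k\,c(x)$.

If $k\ge|E|/\varepsilon$, we return $\lfloor(k+|E|)x\rfloor$. Rounding down loses at most $|E|$ in any cut, so this vector is feasible. It costs at most $(1+\varepsilon)\mathrm{LP}_k$.

From now on, assume $k<|E|/\varepsilon$. Since $k\ge\varepsilon^{-2}$, this gives $\varepsilon^{-1}<|E|$ and $k<|E|^2$. Put $N:=2k|E|$, and let $D=(V,A)$ contain $\lfloor(N+|E|)x_e\rfloor$ copies of each $e\in E$. Then $D$ has polynomial size and is $N$-arc-connected. Moreover,

$$
c(A)\le(1+\varepsilon)N\,c(x). \tag{4}
$$

The algorithm has four steps.

1. Apply Theorem 4.1 to $D$.
2. Let $H$ contain each ear independently with probability $p:=\dfrac{k}{(1-\varepsilon)(1-2\varepsilon)N}$.
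3. Apply Theorem 2.2 to $H$ with root $n$, once for entering arcs and once for leaving arcs. Let $y^-$ and $y^+$ be the resulting integral optimum solutions.
4. Return $H+y^-+y^+$, regarded as a multiset of arcs of $E$.

The algorithm runs in polynomial time, and its output is always feasible. It remains to bound the cost of the two repairs. We treat $y^-$. Reversing all arcs and using out-gaps gives the same bound for $y^+$.

### 7.2 Witnesses for deficient cuts

In this subsection, fix a successful decomposition. Call a nonempty set $U\subseteq V\setminus\{n\}$ *deficient* if $d_H^-(U)<k$.

For a vertex $z$, consider the maximal blocks of consecutive positions of an ear $P$ whose vertices are all smaller than $z$. We call such a block a *$z$-run*, unless it contains the first position of $P$. For $X\subseteq\{1,\dots,z-1\}$, define

$$
\nu_P(X,z):=\min\{M,\ \text{number of $z$-runs of $P$ that contain a vertex of $X$}\}.
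$$

Every $z$-run is immediately preceded by a vertex that is at least $z$. So if $U\subseteq\{1,\dots,z-1\}$, then every $z$-run that meets $U$ contains the head of an arc of $P$ entering $U$. Therefore

$$
d_P^-(U)\ge\nu_P(X,z)\qquad\text{whenever }X\subseteq U\subseteq\{1,\dots,z-1\}. \tag{5}
$$

**Definition 7.1.** Let $a\in A$ and $z\in Z(a)$. Starting at the head of $a$, follow the ear containing $a$ for as long as the vertices are smaller than $z$. Let $X_j$ be the set of vertices in the first $j$ positions of this walk. If some $j$ satisfies

$$
\sum_P\nu_P(X_j,z)\ge(1-2\varepsilon)N, \tag{6}
$$

where the sum is over all ears, then let $X(a,z):=X_j$ for the smallest such $j$. The pair $(a,z)$ *fails* if $X(a,z)$ is defined and

$$
\sum_{P\text{ sampled}}\nu_P(X(a,z),z)<k .
$$

The arc $a$ is *flagged* if $(a,z)$ fails for some $z\in Z(a)$.

The sets $X(a,z)$ depend on the decomposition only. In particular, they depend neither on the sample nor on any cut.

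**Lemma 7.2.** *Every arc $a$ is flagged with probability at most $\eta^5|Z(a)|$.*

*Proof.* Suppose that $X(a,z)$ is defined. The sampled sum in Definition 7.1 has independent terms in $[0,M]$. By (6), its mean is at least $(1-2\varepsilon)pN=k/(1-\varepsilon)$. By (2) and (3), the pair fails with probability at most $\exp(-\varepsilon^2k/(2M))\le\eta^5$. Now sum over $z\in Z(a)$. ∎

**Lemma 7.3.** *Every deficient set is entered by at least $\varepsilon N$ flagged arcs.*

*Proof.* Let $U$ be deficient, and let $v$ be its largest vertex. Sort the marked visits of $v$ by nondecreasing level of their in-gaps. Let $t$ be one of the first $\lceil\varepsilon N\rceil$ visits, and let $z$ be the level of its in-gap. By property 2 we have $z>v$, so $U\subseteq\{1,\dots,z-1\}$.

The in-gap of $t$ contains $z\notin U$ and ends at $v\in U$. Let $a$ be its last arc entering $U$. By property 2, $z\in Z(a)$. We show that $(a,z)$ fails.

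By the choice of $t$, at least

$$
|T_v|-\lceil\varepsilon N\rceil+1\ge(1-2\varepsilon)N
$$

marked visits of $v$ have an in-gap of level at least $z$. Each of these visits is preceded on its ear by a vertex that is at least $z$, so it lies in a $z$-run. No two of them lie in the same $z$-run, because the in-gap of the later visit lies between them. Each ear contains at most $M$ of them by property 1. Hence

$$
\sum_P\nu_P(\{v\},z)\ge(1-2\varepsilon)N .
$$

By the choice of $a$, the walk from the head of $a$ to the visit $t$ stays inside $U$. When it reaches $t$, the set $X_j$ contains $v$ and therefore satisfies (6). Thus $X(a,z)$ is defined and is contained in $U$. By (5),

$$
\sum_{P\text{ sampled}}\nu_P(X(a,z),z)\le d_H^-(U)<k .
$$

So $a$ is flagged. Different choices of $t$ have arc-disjoint in-gaps and therefore give different arcs. ∎

### 7.3 Bounding the cost

**Lemma 7.4.** *$\mathbb E[c(y^-)]\le2\varepsilon\,\mathrm{LP}_k$ and $\mathbb E[c(y^+)]\le2\varepsilon\,\mathrm{LP}_k$.*

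*Proof.* By symmetry, it suffices to consider $y^-$. As $N=2k|E|$ and $|E|\ge n$, property 4 and (3) show that the decomposition is unsuccessful with probability at most $2n\,\eta^{10n}\le\varepsilon$. In that case $c(y^-)\le\mathrm{LP}_k$, because $kx$ is feasible for the LP of Theorem 2.2. This case contributes at most $\varepsilon\,\mathrm{LP}_k$ to the expectation.

Suppose that the decomposition is successful. Give each flagged arc the value $k/(\varepsilon N)$, and add up these values over the copies of each $e\in E$. By Lemma 7.3, the resulting vector is feasible for the LP of Theorem 2.2. Its cost is therefore an upper bound on $c(y^-)$.

We take expectations first over the sample and then over the decomposition. By Lemma 7.2, property 3 and (4), this case contributes at most

$$
\frac{k}{\varepsilon N}\sum_{a\in A}c(a)\,\eta^5\,\mathbb E|Z(a)|
\;\le\;\frac{2\eta^4(1+\varepsilon)}{\varepsilon}\,k\,c(x)
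\;\le\;\varepsilon\,\mathrm{LP}_k . \qquad∎
$$

*Proof of Theorem 1.1.* Assume (3). By (4) and $\varepsilon\le\frac1{10}$,

$$
\mathbb E[c(H)]=p\,c(A)\le\frac{1+\varepsilon}{(1-\varepsilon)(1-2\varepsilon)}\,\mathrm{LP}_k\le(1+6\varepsilon)\,\mathrm{LP}_k .
$$

Together with Lemma 7.4, this bounds the expected total cost by $(1+10\varepsilon)\mathrm{LP}_k$.

We have $k_0(\varepsilon)=\exp\big(O(\varepsilon^{-1}\log\varepsilon^{-1})\big)$. So for every $k$ above an absolute constant, (3) holds with some $\varepsilon=O(\log\log k/\log k)$.

For the remaining values of $k$, apply Theorem 2.2 in both directions with $H=\emptyset$. This costs at most $2\,\mathrm{LP}_k$, which is within the claimed bound for a suitable implied constant. ∎
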